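\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\M{\operatorname{M}}
\def\id{\operatorname{id}}
\def\tr{\operatorname{tr}}
\def\ev{\operatorname{ev}}
\def\gr{\operatorname{gr}}
\def\Tor{\operatorname{Tor}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\CE{\mathcal E}
\def\CF{\mathcal F}
\def\CI{\mathcal I}
\def\CJ{\mathcal J}
\def\CK{\mathcal K}
\def\CL{\mathcal L}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\ft{\mathfrak t}
\def\eps{\varepsilon}

\begin{document}

\title[The finite basis problem for $2\times2$ matrices]
{The finite basis problem for $2\times 2$ matrices in characteristic $2$ and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

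\begin{abstract}
We prove that the polynomial identities of the $2\times2$ matrix algebra over an infinite field of characteristic $2$ follow from those of degree at most $7$. This settles the last open case of the finite basis problem for $2\times 2$ matrices over a field. The same bound holds for $\M_2(\Z)$. The proof uses a trace-absorbing T-ideal, which is a common ideal of the algebra of generic matrices and of its trace algebra, as in the work of Belov-Kanel, Rowen and Vishne on affine algebras. With infinitely many indeterminates the trace algebra is not Noetherian, and we replace the chain condition by a degree bound for the syzygies of its quotient by the common ideal.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small \tableofcontents}

\section{Introduction}

Algebras in this paper are associative with $1$, over a commutative ring $C$. We write $C\{x\}$ for the free algebra on $x_1,x_2,\dots$. A \textbf{T-ideal} is an ideal of $C\{x\}$ stable under all endomorphisms, and it is \textbf{finitely based} if finitely many polynomials generate it as a T-ideal. The basic example is the ideal $\id(R)$ of polynomial identities of an algebra $R$. We put $[a,b]=ab-ba$ and $[a,b,c]=[[a,b],c]$.

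Our aim is to prove that $\id(\M_2(K))$ is finitely based when $K$ is an infinite field of characteristic $2$. The answer over all other fields has been known for some time. In characteristic $0$, Razmyslov \cite{R} found a finite basis in 1973, and Drensky \cite{D1} reduced it to two identities. Mal'tsev and Kuz'min \cite{MK} treated finite fields. Koshlukov \cite{Ko} treated infinite fields of odd characteristic, and a minimal basis in that case is given in \cite{CK}. The remaining case is recorded as open in the recent paper \cite{dS}, and a negative answer has been expected. One reason is the theorem of Vaughan-Lee \cite{VL} that over these same fields the \emph{Lie} algebra of $2\times2$ matrices is not finitely based. Moreover, $\M_2(K)$ has identities which do not come from $\M_2(\Z)$, cf.~\cite{Sc,ADKT}. A survey of finite basis problems is given in \cite{D2}.

We show in Theorem~\ref{main} that the identities of degree at most $7$ generate $\id(\M_2(K))$. In Theorem~\ref{mainZ} we obtain the same statement for $\M_2(\Z)$, and it follows that $\id(\M_2(C))$ is finitely based for every integral domain $C$. The proof also gives the Hilbert series and the codimensions in characteristic $2$ (Corollary~\ref{hilb}). We do not claim that the bound $7$ is sharp.

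Let us indicate why the general theorems on Specht's problem do not apply. Kemer's theorem \cite{Ke} needs characteristic $0$, and in characteristic $p$ there are T-ideals which are not finitely based \cite{B}. The theorem of Belov, proved in full by Belov-Kanel, Rowen and Vishne \cite{BRV}, holds over any Noetherian ring, but only for a fixed finite number of indeterminates. Here the whole difficulty is to bound the number of indeterminates.

We do use the main idea of \cite{BRV}. One finds a T-ideal of a relatively free algebra $A$ that absorbs multiplication by characteristic coefficients, so that it is also an ideal of the algebra $\hat A$ obtained by adjoining them. The action of these coefficients is then described twice, by matrices and by polynomial substitutions, and the two actions are identified. (The description by substitutions goes back to Razmyslov and Zubrilin, cf.~\cite{Zu}.) In \cite{BRV} one finishes by noting that $\hat A$ is Noetherian, which is false in our situation.

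Our argument has three stages. First we present the trace algebra $\hat A$ of the generic $2\times2$ matrices by relations of degree at most $4$ (Proposition~\ref{pres}). Next we observe that in characteristic $2$ the ideal $I$ generated by the triple commutators absorbs traces. The quotient $\hat A/I$ can be written down explicitly, and its syzygies have small degree (Proposition~\ref{tor}). Finally, using only identities of degree at most $7$, we build an $\hat A$-bimodule $M$ mapping onto $I$, on which traces act by substitution (Proposition~\ref{Mprop}). The bound on syzygies forces $M=I$, and the theorem follows.

\section{Preliminary material}

\subsection{Traces of $2\times2$ matrices}

For $2\times 2$ matrices over a commutative ring, the map $a\mapsto\bar a=\tr(a)-a$ is an anti-automorphism. This is equivalent to the linearized Hamilton-Cayley equation
\begin{equation}\label{HC}
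\tr(a)\tr(b)=\tr(ab)+\tr(a)b+\tr(b)a-ab-ba .
\end{equation}
Taking the commutator with $c$ gives
\begin{equation}\label{HC2}
[ab+ba,c]=\tr(a)[b,c]+\tr(b)[a,c].
\end{equation}

\subsection{Generic matrices}

Let $\pi\colon C\{x\}\to \M_2(C[\xi])$ send the $x_i$ to generic matrices, which we again denote by $x_i$. Write $A_C$ for the image of $\pi$ and $\CI_C$ for its kernel. Then $\CI_C$ is a multihomogeneous T-ideal, equal to $\id(\M_2(C))$ when $C$ is an infinite integral domain.

The \textbf{trace algebra} $\hat A_C$ is generated by $A_C$ and the scalars $t_i=\tr(x_i)$. We grade it by giving $t_i$ the same multidegree as $x_i$. For a word $w$, the matrix $\bar w$ is a product of the $\bar x_i=t_i-x_i$, so $\tr(w)=w+\bar w\in\hat A_C$. In view of \eqref{HC},
\begin{equation}\label{onetrace}
\hat A_C=A_C+A_C\tr(A_C).
\end{equation}

\begin{defn}
$\CI'_C$ is the T-ideal generated by the elements of $\CI_C$ of degree at most $7$.
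\end{defn}

\begin{lem}\label{span}
$\CI'_C$ is spanned by the polynomials $uf(w_1,\dots,w_k)v$, where $f\in\CI_C$ is multihomogeneous of degree at most $7$ and $u,v,w_i$ are words. In particular, it is multihomogeneous. For any commutative $C$-algebra $C_1$, its image spans a T-ideal of $C_1\{x\}$. If $C_1$ is flat over $C$, then $\CI_{C_1}=C_1\otimes\CI_C$ and $\CI'_{C_1}=C_1\otimes\CI'_C$.
\end{lem}

\begin{proof}
Replace each indeterminate of $f$ by a sum of new indeterminates. The multihomogeneous components of the result belong to $\CI_C$ and have degree at most $7$. Any evaluation of $f$ in $C_1\{x\}$ is a $C_1$-linear combination of evaluations of such components on words. The last assertion follows since flat base change preserves $\ker\pi$.
\end{proof}

\begin{rem}
A multihomogeneous polynomial of degree at most $7$ involves at most $7$ indeterminates, so $\CI'_C$ is finitely based when $C$ is Noetherian. Also, the $w_i$ can be taken nonempty. Hence our results remain valid if one does not permit the substitution $x_i\mapsto1$.
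\end{rem}

\subsection{A presentation of the trace algebra}

From here until \S\ref{integers}, the base ring is a field $K$ of characteristic $2$, finite or infinite. We drop the subscript $K$ and write $\CF=K\{x\}$. In the free algebra $\CE=K\{x,t\}$ on all the $x_i$ and $t_i$, put
$$\bar x_i=x_i+t_i,\qquad p_{ij}=[x_i,x_j]+t_ix_j+t_jx_i,\qquad q_{ijk}=x_ix_jx_k+\bar x_k\bar x_j\bar x_i .$$
Zubkov \cite{Z} described the identities with characteristic coefficients for matrices of any size, in any characteristic. We need ordinary defining relations of bounded degree, and these can be obtained directly.

\begin{prop}\label{pres}
The algebra $\hat A$ is the quotient of $\CE$ by the relations saying that all $t_i$, $p_{ij}$ and $q_{ijk}$ are central. Thus the kernel $\CK$ of $\CE\to\hat A$ is generated, as an ideal, in degrees at most $4$.
\end{prop}

\begin{proof}
The relations hold in $\hat A$, where $p_{ij}=\tr(x_ix_j)+t_it_j$ and $q_{ijk}=\tr(x_ix_jx_k)$. It is enough to use only the subscripts $1,\dots,m$, for each $m\ge2$. Let $U$ be the algebra defined by these generators and relations, and let $\hat A_m$ be its image in $\hat A$.

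Modulo the ideal $\sum_r t_rU$, the commutators $[x_i,x_j]=p_{ij}$ are central, so
$$q_{ijk}\equiv p_{ij}x_k+p_{ik}x_j+p_{jk}x_i .$$
Taking the commutator with $x_l$, we find that
\begin{equation}\label{pf}
p_{ij}p_{kl}+p_{ik}p_{jl}+p_{jk}p_{il}\in\textstyle\sum_r t_rU .
\end{equation}
Since $U$ is graded, this element is a linear combination of products $t_rw$, with $w$ a word of length $3$ in the $x$'s and $t$'s.

Filter $U$ by assigning the weights $1,4,7$ to the generators $t_i,x_i,p_{ij}$ respectively, and give $\hat A_m$ the quotient filtration. The element $[x_i,x_j]=p_{ij}+t_ix_j+t_jx_i$ has weight at most $7<8$, so $\gr U$ is commutative. The element \eqref{pf} has weight at most $13<14$, so the Pl\"ucker relations hold in $\gr U$. Since $p_{ii}=0$ and $p_{ij}=p_{ji}$, we get surjections
\begin{equation}\label{gr}
G_m[x_1,\dots,x_m,t_1,\dots,t_m]\longrightarrow\gr U\longrightarrow\gr\hat A_m ,
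\end{equation}
where $G_m$ is the homogeneous coordinate ring of the Grassmannian of planes in $K^m$.

The ring $G_m$ is a domain of Krull dimension $2m-3$, so the left side of \eqref{gr} is a domain of dimension $4m-3$. If the composite had a nonzero kernel, the Gelfand-Kirillov dimension of $\hat A_m$ would be less than $4m-3$. But the algebra of $m\geq2$ generic $n\times n$ matrices has dimension $(m-1)n^2+1$ over any field, this being the transcendence degree of the center of its ring of fractions \cite{P1}. Hence both maps in \eqref{gr} are isomorphisms, and $U=\hat A_m$.
\end{proof}

\begin{defn}
Let $\varphi\colon\CF\to R$ be an algebra homomorphism. A \textbf{trace function} for $\varphi$ is a linear map $\tau$ from $\CF$ to the center of $R$ such that
$$\tau(a)\tau(b)=\tau(ab)+\tau(a)\varphi(b)+\tau(b)\varphi(a)+\varphi([a,b]),\qquad a,b\in\CF .$$
\end{defn}

\begin{cor}\label{univ}
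If $\tau$ is a trace function for $\varphi$, there is a homomorphism $\hat A\to R$ with $x_i\mapsto\varphi(x_i)$ and $t_i\mapsto\tau(x_i)$.
\end{cor}

\begin{proof}
The defining equation says that $a\mapsto\varphi(a)+\tau(a)$ reverses products. So $q_{ijk}$ is sent to $\tau(x_ix_jx_k)$, while $p_{ij}$ is sent to $\tau(x_ix_j)+\tau(x_i)\tau(x_j)$. These are central.
\end{proof}

\section{A trace-absorbing T-ideal}

\subsection{The triple commutator}

Let $\CL$ be the T-ideal of $\CF$ generated by $[x_1,x_2,x_3]$, and put $I=\pi(\CL)$. In characteristic $2$, Equation~\eqref{HC2} reads
\begin{equation}\label{triple}
[a,b,c]=\tr(a)[b,c]+\tr(b)[a,c].
\end{equation}
A sum of commutators has trace $0$. Therefore
\begin{equation}\label{absorb}
\tr(z)[u,w]=[[u,z],w],\qquad u\in[A,A],\quad z,w\in A .
\end{equation}
Thus $I$ absorbs traces, and is a common ideal of $A$ and $\hat A$.

To compute the two quotients we use a test algebra. Let $D$ be generated by the $x_i$ and central elements $t_i$, subject to
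$$t_i^2=0,\qquad [x_i,x_j]=t_it_j .$$
(Algebras of this kind serve as the supercommutative algebras of characteristic $2$, cf.~\cite{V}.) It is an iterated Ore extension of $K[t]/(t_1^2,t_2^2,\dots)$. So it has the basis $x^\alpha t_\sigma$, where $x^\alpha=x_1^{\alpha_1}x_2^{\alpha_2}\cdots$ and $t_\sigma=\prod_{i\in\sigma}t_i$ for a finite set $\sigma$.

\begin{lem}\label{D}
$D$ satisfies the identity $[a,b,c]=0$, and there is a homomorphism $\hat A\to D$ with $x_i\mapsto x_i$ and $t_i\mapsto t_i$.
\end{lem}

\begin{proof}
Let $d$ be the derivation of $D$ with $dx_i=t_i$ and $dt_i=0$. Then $d^2$ is a derivation vanishing on the generators, so $d^2=0$. Comparing derivations on the generators gives $[x_i,b]=t_i\,db$, so every $db$ is central. The same comparison, now for fixed $b$, gives $[a,b]=da\,db$. Hence commutators are central, and $d$ yields a trace function for $\CF\to D$. Apply Corollary~\ref{univ}.
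\end{proof}

We write $c_{ij}=[x_i,x_j]$. The first assertion of the next lemma is classical, cf.~\cite{La}.

\begin{lem}\label{L}
As an ideal, $\CL$ is generated by the $[x_i,x_j,x_k]$ and the $[x_ix_j,x_k,x_l]$. The algebra $\CF/\CL$ is isomorphic to the subalgebra $D_0$ of $D$ spanned by the $x^\alpha t_\sigma$ with $|\sigma|$ even. Furthermore, $\CI\subseteq\CL$.
\end{lem}

\begin{proof}
Let $\CL_0\subseteq\CL$ be the ideal generated by the listed elements. Modulo $\CL_0$, the $c_{ij}$ are central and $c_{il}c_{jk}=c_{ik}c_{jl}$. So a product of $c$'s is symmetric in all its subscripts, and vanishes if two of them agree. Hence $\CF/\CL_0$ is spanned by the $x^\alpha c_{i_1i_2}\cdots c_{i_{2k-1}i_{2k}}$ with $i_1<\dots<i_{2k}$. These map to the basis of $D_0$, so $\CL_0$ is the kernel of $\CF\to D$. By Lemma~\ref{D}, this kernel contains both $\CL$ and $\CI$.
\end{proof}

\subsection{The trace algebra modulo the common ideal}

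Put $B=\hat A/I$, and let $S=K[x,t]$ be the commutative polynomial algebra. By Proposition~\ref{pres} and Lemma~\ref{D}, both $S$ and $D$ are quotients of $B$. We write $\ft$ for the ideal generated by the $t_i$, in either of them.

\begin{lem}\label{B}
The algebra $B$ has a basis consisting of the $x^\alpha t^\beta$ and the $x^\alpha e_\sigma$, where $e_\sigma=c_{i_1i_2}t_{i_3}\cdots t_{i_k}$ for $\sigma=\{i_1<\dots<i_k\}$, $k\ge2$. As graded $B$-modules,
$$\ker(B\to S)\cong\ft^2D,\qquad \ker(B\to D)\cong\ft^2S .$$
\end{lem}

\begin{proof}
In $B$ the $c_{ij}$ are central, and $\tr(a)[b,c]=\tr(b)[a,c]$ for $a,b,c\in A$, by \eqref{triple}. In particular $t_ic_{jk}=t_jc_{ik}$. So $c_{i_1i_2}t_{i_3}\cdots t_{i_k}$ is symmetric in its subscripts, and vanishes if two of them agree. Also
$$\tr(x_ix_j)c_{kl}=t_k[x_ix_j,x_l]=t_k(x_ic_{jl}+c_{il}x_j)=(t_jx_i+t_ix_j)c_{kl},$$
which together with \eqref{HC} gives $c_{ij}c_{kl}=t_it_jc_{kl}$. Hence the listed elements span $B$.

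In $S$ the $e_\sigma$ vanish and the $x^\alpha t^\beta$ are independent. In $D$ the $x^\alpha e_\sigma$ become the basis $x^\alpha t_\sigma$ of $\ft^2D$. This proves independence and the first isomorphism, and shows that $B\to S\times D$ is injective. Thus $\ker(B\to D)$ embeds as an ideal of $S$. This ideal contains $t_it_j$, the image of $t_it_j+c_{ij}$. It is contained in $\ft^2S$, because the two maps from $B$ to $S/\ft^2S=D/\ft^2D$ coincide.
\end{proof}

\begin{prop}\label{tor}
$\Tor_n^B(K,K)$ vanishes in degrees greater than $2n$.
\end{prop}

\begin{proof}
Call a graded left $B$-module \textbf{elementary} if it is $S/\fa$ with $\fa$ generated by some of the $x_i$ and $t_i$, or $D/\fa$ with $\fa$ generated by some of the $t_i$. In particular $K$ is elementary. We prove by induction on $n$ that $\Tor_n^B(K,N)$ vanishes in degrees greater than $2n$, for every elementary $N$. This is clear for $n=0$.

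Let $N'$ be the kernel of $B\to N$. By Lemma~\ref{B}, it has a submodule isomorphic to $\ft^2D$ or $\ft^2S$, with quotient $\fa$. We filter these modules by adjoining their generators one at a time, in a well-ordered sequence. The factors are as follows.
\begin{itemize}
\item For $\fa\subset S$, adjoining a variable to the ideal $\fb$ of the preceding ones gives $S/\fb$, with generator in degree $1$.
\item For $\fa\subset D$, adjoining $t_j$ to $\fb$ gives $D/(\fb+t_jD)$, with generator in degree $1$.
\item For $\ft^2S$, take the $t_it_j$ with $i\le j$ in lexicographic order. Adjoining $t_it_j$ gives $S/(t_1,\dots,t_{j-1})$, with generator in degree $2$.
\item For $\ft^2D$, take the $t_it_j$ with $i<j$ in lexicographic order. Adjoining $t_it_j$ gives $D/(t_1,\dots,t_j)$, with generator in degree $2$.
\end{itemize}
All the factors are elementary modules, shifted by at most $2$. Since $\Tor$ commutes with direct limits, the induction hypothesis shows that $\Tor_{n-1}^B(K,N')$ vanishes in degrees greater than $2(n-1)+2$. But $\Tor_n^B(K,N)$ embeds in $\Tor_{n-1}^B(K,N')$.
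\end{proof}

\section{Traces acting by substitution}

We would like to use \eqref{absorb} to define multiplication by $\tr(z)$ on $\CL/\CI'$. It is not clear in advance that the result is independent of the way an element is written in terms of triple commutators. So we let traces act on formal expressions.

\subsection{Formal expressions}

Let $P=\CF\otimes[\CF,\CF]\otimes\CF\otimes\CF$, where $[\CF,\CF]$ is the linear span of the commutators. We write $a\langle u,w\rangle b$ for $a\otimes u\otimes w\otimes b$. This is an $\CF$-bimodule, graded by total degree. An endomorphism of $\CF$ acts on all four factors at once, and the images of $m\in P$ under endomorphisms are called its \textbf{instances}. For $z\in\CF$, define bimodule maps $\ev\colon P\to\CL$ and $\tau_z\colon P\to P$ by
$$\ev(a\langle u,w\rangle b)=a[u,w]b,\qquad \tau_z(a\langle u,w\rangle b)=a\langle[u,z],w\rangle b .$$
The map $\ev$ is onto, and \eqref{absorb} says that
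\begin{equation}\label{compat}
\pi\ev(\tau_zm)=\tr(\pi z)\,\pi\ev(m).
\end{equation}

\begin{defn}
A \textbf{short relation} is an element $m\in P$ of degree at most $6$ with $\ev(m)\in\CI$. We put
$$P_0=\{m\in P:\ \ev(m)\in\CI'\ \text{ and }\ \ev(\tau_zm)\in\CI'\ \text{ for all } z\in\CF\}.$$
\end{defn}

Only one trace appears in the definition of $P_0$. This suffices because \eqref{HC} reduces a product of two traces to single traces.

\begin{lem}\label{P0}
$P_0$ is a graded sub-bimodule of $P$. It contains every instance of a short relation, and is stable under every $\tau_z$.
\end{lem}

\begin{proof}
The first assertion holds since $\CI'$ is a homogeneous ideal and $\tau_z$ is linear in $z$.

Let $m$ be a short relation, and let $y$ be an indeterminate not occurring in $m$. By \eqref{compat}, $\ev(m)$ and $\ev(\tau_ym)$ belong to $\CI$. They have degree at most $7$, so they belong to $\CI'$. Given an endomorphism $\varphi$ and $z\in\CF$, we may arrange that $\varphi(y)=z$ without changing $\varphi(m)$. Then $\ev(\varphi m)=\varphi\ev(m)$ and $\ev(\tau_z\varphi m)=\varphi\ev(\tau_ym)$ belong to $\CI'$, so $\varphi m\in P_0$.

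Now consider, for $y,z\in\CF$ and $m\in P$, the element
\begin{equation}\label{formalHC}
\tau_y\tau_zm+\tau_{yz}m+z\,\tau_ym+y\,\tau_zm+[y,z]\,m .
\end{equation}
When $y,z$ are new indeterminates and $m=x_1\langle[x_2,x_3],x_4\rangle$, it is a short relation, by \eqref{HC} and \eqref{compat}. Taking instances, right multiples and sums, we see that \eqref{formalHC} always lies in $P_0$. If $m\in P_0$, then $\ev$ sends the last four terms into $\CI'$. Hence $\ev(\tau_y\tau_zm)\in\CI'$ for all $y$, and $\tau_zm\in P_0$.
\end{proof}

\subsection{The bimodule of formal expressions}

Put $M=P/P_0$. The map $\pi\ev$ induces a graded surjection $\eps\colon M\to I$.

\begin{prop}\label{Mprop}
The $\CF$-bimodule structure of $M$ comes from a graded $\hat A$-bimodule structure, for which $\eps$ is a homomorphism. Furthermore:
\begin{enumerate}
\item $\eps$ is injective in degrees at most $6$;
\item $\eps(m)\,m'=m\,\eps(m')$ for all $m,m'\in M$;
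\item $M$ is generated as a bimodule in degrees at most $4$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{P0}, the $\tau_z$ act on $M$, and instances of short relations vanish in $M$. In particular (1) holds.

The $\tau_z$ commute with each other on $M$, since $(\tau_{x_4}\tau_{x_5}+\tau_{x_5}\tau_{x_4})\langle[x_1,x_2],x_3\rangle$ is a short relation. So they are central in the algebra that they generate together with the left multiplications. By the vanishing of \eqref{formalHC}, $z\mapsto\tau_z$ is a trace function. Corollary~\ref{univ} now makes $M$ a left $\hat A$-module, with $t_i$ acting as $\tau_{x_i}$. The right-handed version of \eqref{formalHC} vanishes for the same reason, starting from $\langle[x_1,x_2],x_3\rangle x_4$, and makes $M$ a right $\hat A$-module. The two actions commute, and $\eps$ respects them by \eqref{compat}.

(2) The equation
$$\langle u,ww'\rangle=\langle u,w\rangle w'+w\langle u,w'\rangle$$
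comes from a short relation of degree $4$, so it holds in $M$. Hence the elements $\langle u,w\rangle$ generate $M$ as a left module, and also as a right module. Both sides of (2) are left linear in $m$ and right linear in $m'$, so it remains to check that
$$[u,w]\langle u',w'\rangle=\langle u,w\rangle[u',w'] .$$
This comes from a short relation of degree $6$.

(3) $M$ is generated by the elements $m=\langle[a,b],w\rangle$ with $a,b,w$ words. These words may be taken nonempty, since $\langle[x_1,x_2],1\rangle$ is a short relation. Suppose that $\deg m\ge5$. Then $m$ is obtained by substituting nonempty words into a multilinear expression $m_0$ of the same form, of degree $5$. By Lemma~\ref{L} we can write $\ev(m_0)=\sum_j a_j\ev(m_j)b_j$, where the terms are homogeneous of degree $5$ and $\deg m_j\le4$. So $m_0+\sum_j a_jm_jb_j$ is a short relation. Substituting the words gives $m\in\CF_+M+M\CF_+$, where $\CF_+$ is the part of positive degree. We conclude by induction on the degree.
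\end{proof}

\section{Solution of the finite basis problem in characteristic $2$}

Condition (2) of Proposition~\ref{Mprop} is the Peiffer identity, which says that $\eps$ is a crossed module. The next proof adapts the familiar use of crossed modules to study identities among relations.

\begin{prop}\label{iso}
The map $\eps\colon M\to I$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\CJ$ be the kernel of $\CE\to B$, so that $I=\CJ/\CK$. Form the graded $\CE$-bimodule
$$\tilde M=\{(m,j)\in M\oplus\CJ:\ \eps(m)=j+\CK\}.$$
The first projection maps $\tilde M$ onto $M$ with kernel $\CK$. So $\tilde M$ is generated in degrees at most $4$, by Propositions~\ref{pres} and~\ref{Mprop}(3). The second projection $\partial\colon\tilde M\to\CJ$ is onto, with kernel $Z=\ker\eps$.

By Proposition~\ref{Mprop}(2), $\partial(v)v'=v\,\partial(v')$ for all $v,v'\in\tilde M$. Consequently
$$\CJ Z=Z\CJ=0,\qquad \CJ\tilde M=\tilde M\CJ .$$
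Left ideals of a free algebra over a field are free, so $\partial$ splits as a map of left modules. Since $\CJ Z=0$, it follows that $Z\cap\CJ\tilde M=0$. We obtain an exact sequence of graded $B$-bimodules
\begin{equation}\label{ses}
0\to Z\to\tilde M/\CJ\tilde M\to\CJ/\CJ^2\to0 .
\end{equation}

Let $Y$ be the span of the free generators of $\CE$, and let $B^e=B\otimes B^{\operatorname{op}}$. For any quotient $B=\CE/\CJ$ of a free algebra one has the exact sequence of bimodules
$$0\to\CJ/\CJ^2\to B\otimes Y\otimes B\to B\otimes B\to B\to0,$$
cf.~\cite{Le,CQ}. Therefore, as graded spaces,
$$\Tor_1^{B^e}(\CJ/\CJ^2,K)\cong\Tor_3^{B^e}(B,K)\cong\Tor_3^B(K,K),$$
and \eqref{ses} yields the exact sequence
$$\Tor_3^B(K,K)\to Z\otimes_{B^e}K\to(\tilde M/\CJ\tilde M)\otimes_{B^e}K .$$
The left term vanishes in degrees greater than $6$ by Proposition~\ref{tor}, and the right term vanishes in degrees greater than $4$. By the graded Nakayama lemma, $Z$ is generated in degrees at most $6$. But $Z$ is zero in these degrees, by Proposition~\ref{Mprop}(1).
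\end{proof}

\begin{thm}\label{main}
For any field $K$ of characteristic $2$ we have $\CI_K=\CI'_K$. In particular, if $K$ is infinite, every polynomial identity of $\M_2(K)$ is a consequence of its identities of degree at most $7$, and $\id(\M_2(K))$ is finitely based.
\end{thm}

\begin{proof}
Let $f\in\CI$. By Lemma~\ref{L}, $f\in\CL$, so $f=\ev(m)$ for some $m\in P$. The class of $m$ lies in $\ker\eps$, so $m\in P_0$ by Proposition~\ref{iso}. Hence $f=\ev(m)\in\CI'$.
\end{proof}

\section{Solution of the finite basis problem over integral domains}\label{integers}

We pass to $\Z$ one prime at a time. Two known results are needed. We write $\gamma_n=\frac1{n+1}\binom{2n}{n}$ for the Catalan numbers.

\begin{itemize}
\item[(a)] (\cite{Ko,CK}) Over an infinite field of odd characteristic, the identities of $2\times2$ matrices follow from three multilinear identities of $\M_2(\Z)$, of degrees $4$, $5$ and $6$. These are the standard identity, the linearized Hall identity, and an identity of Razmyslov (with a power of $2$ cleared from the denominator).
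\item[(b)] (\cite{P2}) The parts of $\hat A_\Q$ and $A_\Q$ that are multilinear in $x_1,\dots,x_n$ have dimensions $\gamma_{n+1}$ and $\gamma_{n+1}-\binom n3+1-2^n$, respectively.
\end{itemize}

At the prime $2$, Theorem~\ref{main} is not quite enough, since some identities in characteristic $2$ do not lift to $\Z$. They are measured by the torsion in the $A_\Z$-bimodule $Q=\hat A_\Z/A_\Z$.

\subsection{Torsion}

\begin{defn}
Let $N$ be a $\Z\{x\}$-bimodule and $r\geq1$. An \textbf{$r$-form} with values in $N$ is an alternating multilinear map $\eta\colon\Z\{x\}^r\to N$ which is a derivation in each argument, and whose values commute with all elements of $\Z\{x\}$. We put $\eta^{(0)}=\eta$ and
$$\eta^{(k+1)}(a,b,\dots)=[a,b]\,\eta^{(k)}(\dots).$$
\end{defn}

\begin{lem}\label{forms}
Each $\eta^{(k)}$ is an $(r+2k)$-form. The sub-bimodule generated by the values of $\eta$ is spanned by the elements
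\begin{equation}\label{formspan}
x^\alpha\eta^{(k)}(x_{i_1},\dots,x_{i_{r+2k}}),\qquad k\ge0,\quad i_1<\dots<i_{r+2k}.
\end{equation}
\end{lem}

\begin{proof}
Display only the first argument of $\eta$. From $\eta(ab)=a\eta(b)+b\eta(a)$ we get $\eta([a,b])=0$, and also, on commuting with $v$,
$$[a,v]\eta(b)+[b,v]\eta(a)=0 .$$
This shows that $\eta^{(1)}$ is alternating. Taking $a$ to be a commutator shows that triple commutators annihilate the values of $\eta$. Hence the values of $\eta^{(1)}$ commute with $\Z\{x\}$, and $\eta^{(1)}$ is a derivation in its third argument, so in all of them. The first assertion follows by induction.

The sub-bimodule is spanned by words times values of the $\eta^{(k)}$ on indeterminates. Interchanging adjacent letters of the word changes such an element by a shorter word times a value of $\eta^{(k+1)}$. This gives \eqref{formspan}.
\end{proof}

By Corollary~\ref{univ}, the natural surjection $\hat A_\Z/2\hat A_\Z\to\hat A_{\F_2}$ has an inverse, so we identify these algebras. Taking $D$ over $\F_2$, we also have a map $Q\to D/D_0$.

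\begin{lem}\label{torsion}
The map $\omega(a,b,c)=\tr(a)[b,c]+A_\Z$ is a $3$-form with values in $Q$. The torsion subgroup of $Q$ is killed by $2$, and the elements \eqref{formspan} for $\eta=\omega^{(1)}$ form a basis of it over $\F_2$.
\end{lem}

\begin{proof}
By \eqref{HC2}, $\omega$ is alternating. It is a derivation in $c$, and so in each argument. It vanishes when its first argument is a commutator, so $[b,\omega(a,c,c')]=\omega(a,b,[c,c'])=0$. Thus $\omega$ is a $3$-form. Let $Q_1\supseteq Q_2$ be the sub-bimodules generated by the values of $\omega$ and of $\omega^{(1)}$, respectively.

For $z,w\in A_\Z$ and a commutator $u$ in $A_\Z$, Equation~\eqref{HC2} gives $\tr(z)[u,w]=[zu+uz,w]$. By \eqref{onetrace}, the ideal $W$ of $\hat A_\Z$ generated by all such $[u,w]$ is therefore contained in $A_\Z$. Modulo $W$ we have $0\equiv[zu+uz,w]\equiv2[z,w]u$. Multiplying by a trace, we get $2\omega^{(1)}=0$, so $2Q_2=0$. The elements \eqref{formspan} for $\omega^{(1)}$ span $Q_2$. They are independent over $\F_2$, since their images in $D/D_0$ are the $x^\alpha t_\sigma$ with $|\sigma|\ge5$ odd.

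It remains to show that $Q/Q_2$ is torsionfree. The quotient of $\hat A_\Z$ by its commutator ideal is the polynomial ring $\Z[x,t]$, as one sees on diagonal matrices. By \eqref{onetrace}, the image of that ideal in $Q$ is $Q_1$. So $Q/Q_1=\Z[x,t]/\Z[x]$ is torsionfree, and its multilinear part of degree $n$ has rank $2^n-1$. By (b), the multilinear part of $Q_1/Q_2$ then has rank $\binom n3$.

Let $X$ be the $\Z$-span of the $x_i$. The form $\omega$ gives a surjection $\Z[x]\otimes\bigwedge^3X\to Q_1/Q_2$, compatible with linear substitutions. After tensoring with $\Q$ it is bijective on multilinear parts, by the ranks just computed. In characteristic $0$ this implies that it is bijective. Since $\Z[x]\otimes\bigwedge^3X$ is torsionfree, the original surjection is an isomorphism.
\end{proof}

\subsection{The main theorem over $\Z$}

\begin{thm}\label{mainZ}
Every polynomial identity of the ring $\M_2(\Z)$ is a consequence of its identities of degree at most $7$.
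\end{thm}

\begin{proof}
The multihomogeneous components of $\CI_\Z$ are finitely generated groups, so it suffices to show that $\CI_\Z=\CI'_\Z+p\CI_\Z$ for every prime $p$. Since $A_\Z$ is torsionfree, this says that $\CI_\Z$ and $\CI'_\Z$ have the same image in $\F_p\{x\}$. For odd $p$ this follows from (a), applied over $\bar\F_p$, and Lemma~\ref{span}.

Let $p=2$, and let $\CJ'\subseteq\CJ_0$ be the images of $\CI'_\Z\subseteq\CI_\Z$ in $\F_2\{x\}$. These are T-ideals contained in $\CI=\CI_{\F_2}$, and they agree in degrees at most $7$. Reducing $0\to A_\Z\to\hat A_\Z\to Q\to0$ modulo $2$ gives
$$\CI/\CJ_0=\ker(A_\Z/2A_\Z\to\hat A_{\F_2})\cong\{v\in Q: 2v=0\}.$$
This isomorphism respects multidegrees, the bimodule structures and substitutions. Using Lemma~\ref{torsion}, choose a multilinear $h\in\CI$ corresponding to $\omega^{(1)}(x_1,\dots,x_5)$.

Thus $h$ defines a $5$-form with values in $\CI/\CJ_0$. The axioms of a $5$-form are expressed by polynomials of degree at most $6$, so $h$ also defines a $5$-form with values in $\CI/\CJ'$. Let $N\subseteq\CI/\CJ'$ be the sub-bimodule generated by its values. By Lemmas~\ref{forms} and~\ref{torsion}, a spanning family of $N$ maps to a basis of $\CI/\CJ_0$. Hence $N\to\CI/\CJ_0$ is an isomorphism, and so $N$ agrees with $\CI/\CJ'$ in degrees at most $7$. Since $N$ is stable under substitutions, Theorem~\ref{main} implies $N=\CI/\CJ'$. Therefore $\CJ'=\CJ_0$.
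\end{proof}

\begin{cor}
For every integral domain $C$, the T-ideal $\id(\M_2(C))$ of $C\{x\}$ is finitely based.
\end{cor}

\begin{proof}
If $C$ is finite, it is a field, and we quote \cite{MK}. Otherwise $\id(\M_2(C))=\CI_C$, and $C$ is flat over its prime ring $C_0$. We have $\CI_{C_0}=\CI'_{C_0}$, by Theorem~\ref{mainZ} for $\Z$, by Theorem~\ref{main} for $\F_2$, and by (a) and Lemma~\ref{span} for $\F_p$ with $p$ odd. A finite basis over $C_0$ is then a basis over $C$, by Lemma~\ref{span}.
\end{proof}

\subsection{Application to the relatively free algebra}

We write $s_\lambda$ for the Schur functions in $z_1,\dots,z_m$, and put $\Pi=\prod_i(1-z_i)^{-1}$.

\begin{cor}\label{hilb}
Let $K$ be an infinite field of characteristic $2$. The algebra of $m$ generic $2\times2$ matrices over $K$ has the Hilbert series
$$\Pi^2\sum_{k\ge1}s_{(k,k)}+\Pi\Bigl(1-\sum_{k\ge1}s_{(1^{2k+1})}\Bigr).$$
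For $n\geq 1$, the $n$-th codimension of $\M_2(K)$ is $\gamma_{n+1}-3\cdot2^{n-1}+n+1$.
\end{cor}

\begin{proof}
Since $\hat A/I=B$ and $A/I\cong D_0$, the Hilbert series satisfy $H_A=H_{\hat A}-H_B+H_{D_0}$. By \eqref{gr}, Lemma~\ref{B} and Lemma~\ref{L},
$$H_{\hat A}=\Pi^2\sum_{k\ge0}s_{(k,k)},\qquad H_B=\Pi^2+\Pi\sum_{k\ge2}s_{(1^k)},\qquad H_{D_0}=\Pi\sum_{k\ge0}s_{(1^{2k})}.$$
The coefficients of $z_1\cdots z_n$ in these series are $\sum_k\binom n{2k}2^{n-2k}\gamma_k=\gamma_{n+1}$ (Touchard's identity), $2^{n+1}-n-1$, and $2^{n-1}$.
\end{proof}

The first five codimensions are $1,2,6,23,90$, whereas in characteristic $0$ they are $1,2,6,23,91$. The difference in degree $5$ is accounted for by the polynomial $h$ above, and agrees with the extra multilinear identity found in \cite{ADKT}.

\end{document}
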